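\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfy}{\mathbf y}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sR}{\mathsf R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\BL}{\mathrm{BL}}

\title{Sharp estimates for oscillatory integral operators of finite contact order in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study H\"ormander-type oscillatory integral operators with positive definite phases in odd dimensions $n\ge3$. Suppose that the phase has contact order at most $k$, where $k$ exceeds a constant depending only on $n$. We prove $L^p$ bounds with the optimal decay for
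\[
p\ge 2+\frac{8(k-1)}{(n-1)(3k-2)},
\]
and show that this range is sharp. We also determine the sharp decay below this exponent, down to $p=2+8/(3n-2)$. For $n=3$, the gain over $10/3$ is four times the one obtained by Dai, Gong, Guo and Zhang.

For Riemannian distance functions, we express the contact order through the covariant derivatives of the Jacobi operator. This gives new bounds for Carleson--Sj\"olin operators on odd dimensional manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the effect of the curvature of a phase function on the $L^p$ bounds of the associated oscillatory integral operator. We first recall the operators and the earlier work, and then fix notation. The new results are in Section \ref{sec:main}.

\subsection{H\"ormander-type oscillatory integrals}

Write $\bfx=(x,t)\in\R^{n-1}\times\R$, and for $N\ge1$ let
\[
T_Nf(\bfx):=\int_{\R^{n-1}}e^{iN\phi(\bfx;y)}a(\bfx;y)f(y)\,dy .
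\]
The amplitude $a$ is smooth and is supported in a ball of radius $\epsilon_\phi$ about the origin, with $\epsilon_\phi$ small depending on $\phi$. We call the smooth phase $\phi$ \underline{positive definite} if it can be put in the normal form
\[
\phi(\bfx;y)=x\cdot y+t\langle y,Ay\rangle+O(|t||y|^3+|\bfx|^2|y|^2)
\]
with $A$ positive definite. The problem is to find the exponents $p$ for which
\begin{equation}\label{eq:goal}
\|T_Nf\|_{L^p(\R^n)}\lesssim_{\phi,a,p,\epsilon}N^{-\frac np+\epsilon}\|f\|_{L^p(\R^{n-1})}
\end{equation}
holds for all $\epsilon>0$. For $\phi=x\cdot y+t|y|^2$ the answer is $p\ge 2n/(n-1)$, by the recent manuscript \cite{Ope26}, which we will not use. Bourgain \cite{Bou91} discovered that other phases can behave worse. The worst behaviour is known exactly.

\begin{theorem}[Lee \cite{Lee06}; Guth, Hickman and Iliopoulou \cite{GHI19}]\label{thm:GHI}
Let $n$ be odd and $\phi$ positive definite. Then \eqref{eq:goal} holds for $p\ge2+\frac{8}{3(n-1)}$. For some such phases it fails for all smaller $p$.
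\end{theorem}

In the extremal examples, which go back to Minicozzi and Sogge \cite{MS97} and Bourgain and Guth \cite{BG11}, wave packets in all directions stay close to a submanifold of dimension $(n+1)/2$. Contact orders were introduced in \cite{DGGZ24} to measure how long this can last.

\begin{theorem}[Dai, Gong, Guo and Zhang \cite{DGGZ24}]\label{thm:DGGZ}
Let $n=3$, $k\ge4$, and let $\phi$ be positive definite and of contact order $\le k$ at the origin. Then \eqref{eq:goal} holds for $p\ge\frac{10}3-\frac1{9k-6}$.
\end{theorem}

Chen, Gan, Guo, Hickman, Iliopoulou and Wright \cite{CGG25} went beyond the universal exponents in odd dimensions, for analytic translation-invariant phases that satisfy a non-compression hypothesis. Guo, Liu and Xi \cite{GLX25} defined a contact order in higher dimensions, and used it to bound the dimension of curved Kakeya sets for generic phases. Ballesta-Yag\"ue, Hickman and Roy \cite{BHR26} study estimates beyond the universal ones for phases of arbitrary signature. Our aim is to find the exact dependence of the exponent on the contact order.

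\subsection{Carleson--Sj\"olin operators on manifolds}

On a Riemannian manifold $\cM$, consider
\[
T_N^{(\cM)}f(\bfx):=\int_{\cM}e^{iN\operatorname{dist}(\bfx,\bfy)}a(\bfx;\bfy)f(\bfy)\,d\bfy ,
\]
where $a$ is supported near the diagonal but away from it. Restricting $\bfy$ to a hypersurface transverse to the geodesics gives a positive definite phase, the \underline{reduced phase}; see \cite[Section 5.2]{DGGZ24}.

In dimension three, Sogge's chaotic curvature condition \cite{Sog99} implies that the reduced phase has contact order $\le4$ \cite{DGGZ24}. Dai, Gong and Guo \cite{DGG26} characterised all contact orders in dimension three by curvature conditions. They also showed that no manifold satisfies Sogge's original condition in every direction. Contact orders larger than four therefore cannot be avoided on manifolds.

\bigskip
\noindent{\bf Notations.}
\begin{enumerate}
\item Throughout, $n=2m+1$ with $m\ge1$. Matrices are real and of size $2m\times2m$, unless they are blocks.
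\item $\wedge^{m+1}M$ is the matrix of the $(m+1)\times(m+1)$ minors of $M$. Its operator norm is the product of the $m+1$ largest singular values of $M$.
\item $X\lesssim Y$ means $X\le CY$ with $C$ independent of $N$ and $f$.
\item $\mathcal N_\rho(Z)$ is the $\rho$-neighbourhood of $Z$, and $|Z|$ is its Lebesgue measure.
\end{enumerate}

\section{Statement of main results}\label{sec:main}

The curves associated with $\phi$ are the graphs $x=X(t;y,w)$ defined by $\nabla_y\phi(X,t;y)=w$. We call $y$ the frequency of the curve. Put
\[
H(t;y,w):=(\nabla_y^2\phi)(X(t;y,w),t;y).
\]
Differentiating the defining equation shows that $\partial_wX$ is invertible and that
\begin{equation}\label{eq:var}
\partial_yX=-\partial_wX\cdot H .
\end{equation}

\begin{definition}\label{def:contact}
Let $H(t)$ be the above matrix along the curve of frequency $0$ through the origin. We say that $\phi$ has \underline{contact order} $\le k$ at the origin if
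\[
\wedge^{m+1}\big(Q+H(t)P\big)\ne O(|t|^{k+1})\qquad(t\to0)
\]
for all matrices $P,Q$ with $\ker P\cap\ker Q=\{0\}$.
\end{definition}

By \eqref{eq:var}, the condition says that no $2m$-dimensional space of variation fields of the curve evaluates to a space of dimension $m$ up to order $k$. In particular it does not depend on the coordinates.

For $n=3$ it follows from the condition used in Theorem \ref{thm:DGGZ}. Indeed, $\det(Q+HP)$ is a non-trivial linear combination of $1,H_{11},H_{12},H_{22}$ and $\det H$, and the condition in \cite{DGGZ24} says that these five functions have independent $k$-jets.

Denote
\[
p_k:=2+\frac{8(k-1)}{(n-1)(3k-2)},\qquad
\alpha_k(p):=\frac{2k-2}{(2k-1)p}\,\max\Big\{0,\frac{p_k-p}{p_k-2}\Big\}.
\]

\begin{theorem}\label{thm:main}
For every odd $n\ge3$ there exists $k_0(n)$ with the following property. Let $k\ge k_0(n)$, and let $\phi$ be a smooth positive definite phase of contact order $\le k$ at the origin. If $\epsilon_\phi$ is small enough, then
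\begin{equation}\label{eq:main}
\|T_Nf\|_{L^p(\R^n)}\lesssim_{\phi,a,p,\epsilon}N^{-\frac np+\alpha_k(p)+\epsilon}\|f\|_{L^p(\R^{n-1})}
\end{equation}
for all $p\ge2+\frac8{3n-2}$, $\epsilon>0$ and $N\ge1$. In particular, \eqref{eq:goal} holds for all $p\ge p_k$.
\end{theorem}

For $n=3$ we have $p_k=\frac{10}3-\frac4{9k-6}$, to be compared with Theorem \ref{thm:DGGZ}. As $k\to\infty$, $p_k$ tends to the exponent in Theorem \ref{thm:GHI}. The next result shows that the power of $N$ in \eqref{eq:main} is optimal for every $p$ covered by the theorem.

\begin{theorem}\label{thm:sharp}
For every $k\ge\max\{4,m+1\}$ there is an analytic positive definite phase of contact order $\le k$ at the origin such that, whenever $a(0;0)\ne0$ and $N$ is large,
\[
\|T_N\|_{L^\infty\to L^p}\gtrsim N^{-\frac np+\alpha_k(p)}\qquad\text{for all }p\ge2 .
\]
\end{theorem}

On manifolds, Definition \ref{def:contact} is a condition on the curvature tensor $R$. For a unit vector $v$, let $\sR^{(i)}_v:=(\nabla_v^iR)(\cdot,v)v$. This is a symmetric operator on $v^\perp$.

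\begin{theorem}\label{thm:curv}
Let $k\ge\max\{3,m+1\}$. Consider the reduced phase at a point $\bfx_0\in\cM$, along a geodesic with direction $v$ at $\bfx_0$. It has contact order $\le k$ if and only if $\sR_v^{(0)},\dots,\sR_v^{(k-3)}$ have no common invariant subspace of dimension $m$.
\end{theorem}

For $n=3$, a characterisation of this kind is due to \cite{DGG26}. A partition of unity and Fubini's theorem now give the following.

\begin{corollary}
Let $k\ge k_0(n)$. Suppose that for every $(\bfx,\bfy)\in\operatorname{supp}a$, the direction at $\bfx$ of the geodesic to $\bfy$ satisfies the condition in Theorem \ref{thm:curv}. Then, for $p\ge2+\frac8{3n-2}$,
\[
\|T^{(\cM)}_Nf\|_{L^p(\cM)}\lesssim_\epsilon N^{-\frac np+\alpha_k(p)+\epsilon}\|f\|_{L^p(\cM)} .
\]
\end{corollary}

One would like to know the sharp exponent for every contact order and in every dimension, and we do not achieve this. If the contact order is smaller than $k_0(n)$, as it is for a generic phase, Theorem \ref{thm:main} applies with $k=k_0(n)$, but we make no claim of sharpness. Even dimensions are not treated. There the narrow case of the Bourgain--Guth argument is also critical, while our method only improves the broad case.

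\medskip
Let us describe the proof of Theorem \ref{thm:main}. As in \cite{DGGZ24}, polynomial partitioning reduces matters to counting the wave packets tangent to a variety of dimension $m+1$. That argument loses because the gain from this count and the gain from the cellular steps cannot be multiplied. We recover the loss in two steps.

First, we show that a variety with many tangent wave packets gives rise to a long and almost flat smooth submanifold. This allows us to split the function into pieces with small $L^2$ norms and almost disjoint spatial supports. The submanifold is produced by Bourgain's bush argument \cite{Bou91b}.

Second, we prove polynomial Wolff axioms for curves that are tangent to several varieties at separated times. These are much stronger than the axioms for a single variety. Their proof follows Katz and Rogers \cite{KR18} and Guo, Wang and Zhang \cite{GWZ24}. We apply them through Wolff's two-ends induction \cite{Wol01}, which was combined with polynomial partitioning by Wang \cite{Wan22}.

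\section{Proofs of Theorem \ref{thm:sharp} and Theorem \ref{thm:curv}}

\subsection{Preliminaries on Jacobi fields}

Let $\sR(t)$ be a smooth symmetric matrix. A \underline{Jacobi matrix} is a solution of $\sJ''+\sR\sJ=0$ with $\ker\sJ(0)\cap\ker\sJ'(0)=\{0\}$.

\begin{lemma}\label{lem:jacobi}
Let $k\ge\max\{3,m+1\}$. There is a Jacobi matrix with $\wedge^{m+1}\sJ=O(|t|^{k+1})$ if and only if some $m$-dimensional subspace is invariant under $\sR^{(i)}(0)$ for all $0\le i\le k-3$.
\end{lemma}

\begin{proof}
Fix an $m$-dimensional subspace $E$, and write matrices in blocks with respect to $E\oplus E^\perp$. Consider the initial data
\begin{equation}\label{eq:data}
\sJ(0)=\begin{bmatrix}I&0\\0&0\end{bmatrix},\qquad
\sJ'(0)=\begin{bmatrix}0&I\\F&0\end{bmatrix}.
\end{equation}
Then $\wedge^{m+1}\sJ$ vanishes to the same order as the Schur complement
\[
\Sigma:=\sJ_{22}-\sJ_{21}\sJ_{11}^{-1}\sJ_{12}.
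\]
We have $\Sigma=-t^2F+O(|t|^3)$. If $F=0$ and $\sR_{21}=t^lB+O(|t|^{l+1})$, the equation gives
\[
\sJ_{21}=\frac{-t^{l+2}B}{(l+1)(l+2)}+O(|t|^{l+3}),\qquad
\sJ_{22}=\frac{-t^{l+3}B}{(l+2)(l+3)}+O(|t|^{l+4}),
\]
and hence
\begin{equation}\label{eq:schur}
\Sigma=\frac{2t^{l+3}B}{(l+1)(l+2)(l+3)}+O(|t|^{l+4}).
\end{equation}
So $\Sigma=O(|t|^{k+1})$ exactly when $F=0$ and $\sR_{21}=O(|t|^{k-2})$. The last condition is the stated invariance of $E$.

It remains to show that a Jacobi matrix with $\wedge^{m+1}\sJ=O(|t|^{k+1})$ has the form \eqref{eq:data} after a constant change of columns. Let $t^{a_1},\dots,t^{a_{2m}}$, with $\infty\ge a_1\ge\dots\ge a_{2m}$, be the Smith normal form of its Taylor series. Then $a_m+\dots+a_{2m}\ge k+1>m+1$, so $a_m\ge2$.

The number of $i$ with $a_i\ge2$ is the dimension of
\[
\{u\in\ker\sJ(0):\sJ'(0)u\in\operatorname{im}\sJ(0)\}.
\]
Since $\sJ'(0)$ is injective on $\ker\sJ(0)$, this dimension is at most the rank of $\sJ(0)$, which is the number of $i$ with $a_i=0$. Both numbers must therefore equal $m$. Thus $\sJ'(0)$ maps $\ker\sJ(0)$ onto $E:=\operatorname{im}\sJ(0)$, and \eqref{eq:data} follows.
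\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curv}]
The curves of the reduced phase are the geodesics near the given one \cite[Section 3.1]{DGGZ24}. Their variation fields, modulo the tangent direction, are the normal Jacobi fields. Write these in a parallel frame. By \eqref{eq:var}, the matrices $Q+H(t)P$ agree with the Jacobi matrices of $\sR=R(\cdot,\dot\gamma)\dot\gamma$, up to a smooth invertible left factor and a change of parameter. Neither affects orders of vanishing, so Lemma \ref{lem:jacobi} applies.
\end{proof}

\subsection{The example}

We prove Theorem \ref{thm:sharp}. Let $\sR(t)=\sR_0+t^{k-3}\sR_1$, where $\sR_0$ is diagonal with distinct entries and all entries of $\sR_1$ equal $1$. The invariant subspaces of $\sR_0$ are the coordinate subspaces, and no proper non-zero one is invariant under $\sR_1$.

Let $C$ and $S$ solve the Jacobi equation with
\[
C(0)=I,\quad C'(0)=\Gamma:=\begin{bmatrix}0&I\\I&0\end{bmatrix},\qquad S(0)=0,\quad S'(0)=I,
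\]
and put $H:=C^{-1}S$. The Wronskian identities give $H'=(C^TC)^{-1}$, and $H(0)=0$. Hence $H$ is symmetric, and
\[
\phi(x,t;y):=x\cdot y+\tfrac12\langle H(t)y,y\rangle
\]
is positive definite. The Jacobi matrices are exactly the matrices $C(Q+HP)$, with $Q=\sJ(0)$ and $P=\sJ'(0)-\Gamma\sJ(0)$. By Lemma \ref{lem:jacobi}, $\phi$ has contact order $\le k$.

Take \eqref{eq:data} with $F=0$, where $E$ is spanned by the first $m$ coordinate vectors. Then $P$ is invertible, and $\Sigma=O(|t|^k)$ by \eqref{eq:schur}. Put $M=QP^{-1}$. It follows that for $|y|\le1$ the point
\[
-(M+H(t))y=-C^{-1}\sJ P^{-1}y
\]
lies within $O(|t|^k)$ of an $m$-dimensional subspace that depends only on $t$.

Let $r=N^{(2k-2)/(2k-1)}$, so that $(r/N)^k=r^{1/2}/N$. Tile a small fixed cube about the origin by cubes $\theta$ of side $r^{-1/2}$ and centre $y_\theta$, and put $f_\theta(y)=e^{iNMy_\theta\cdot y}\mathbf 1_\theta(y)$. For a small constant $c$ we have $|T_Nf_\theta|\gtrsim r^{-m}$ on the tube
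\[
|t|\le cr/N,\qquad |x+(M+H(t))y_\theta|\le cr^{1/2}/N .
\]
There are about $r^m$ tubes, and all lie in a set of measure $V\simeq(r/N)(r^{1/2}/N)^m$. Their average multiplicity on this set is $\gtrsim r^m(r^{1/2}/N)^m$. By the inequalities of Khintchine and H\"older, some $f=\sum\pm f_\theta$ satisfies
\[
N^n\|T_Nf\|_p^p\gtrsim N^nV\,(r^{1/2}N)^{-mp/2}=r\,(r^{1/2}N)^{-m(p-2)/2}=r^{(p_k-p)/(p_k-2)} .
\]
This proves the theorem for $p\le p_k$. For $p>p_k$, take $f$ to be the indicator function of a small ball, so that $|T_Nf|\gtrsim1$ on a ball of radius $c/N$. \qed

\section{Proof of Theorem \ref{thm:main}}

By interpolation with the $L^\infty$ bound, we may assume $p\le p_k$. Denote
\[
\mu:=\frac2{p-2},\qquad \mu_k:=\frac2{p_k-2}=\frac{3m}2+\frac m{2k-2},
\]
so that $\mu_k\le\mu\le\frac{3m}2+\frac14$. Denote also
\[
R_*:=N^{\frac{2k-2}{2k-1}},\qquad \cQ:=R_*^{1-\mu_k/\mu}=N^{p\alpha_k(p)} .
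\]
With $T^Nf(\bfx):=T_Nf(\bfx/N)$, we need to prove $\|T^Nf\|_p^p\lesssim N^\epsilon\cQ\|f\|_p^p$.

We use the contact order only through the following inequality. For all $y,w$ and $t_0,\dots,t_k$ near $0$, and for every matrix $M$,
\begin{equation}\label{eq:contact}
\max_l\big\|\wedge^{m+1}\big(M-H(t_l;y,w)\big)\big\|\gtrsim\min_l\prod_{l'\ne l}|t_l-t_{l'}| .
\end{equation}
To see this, choose $P$ so that $Q=-MP$ satisfies $P^TP+Q^TQ=I$. Then $\|P\|\le1$, so every entry of $\wedge^{m+1}(Q+HP)$ is bounded by $\|\wedge^{m+1}(M-H)\|$. The pairs $(P,Q)$ with $P^TP+Q^TQ=I$ form a compact set. By Definition \ref{def:contact} and continuity, there are an entry $g$ and an $i\le k$ with $|g^{(i)}|\gtrsim1$ on a fixed neighbourhood of $0$, uniformly in $(P,Q,y,w)$. The divided difference of $g$ at $t_0,\dots,t_i$ is then $\gtrsim1$ in absolute value, which gives \eqref{eq:contact}.

Next we recall the $(m+1)$-broad norm of \cite{GHI19}. Decompose $f=\sum f_\kappa$ into pieces supported on caps $\kappa$ of size $K^{-1}$. For a ball $B$ of radius $K^2$, let
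\[
\mathrm{Br}_A(B):=\min_{V_1,\dots,V_A}\ \max_{\kappa}\|T^Nf_\kappa\|^p_{L^p(B)} .
\]
Here the $V_i$ are $m$-dimensional subspaces of $\R^n$, and $\kappa$ runs over the caps whose directions on $B$ make an angle $>K^{-1}$ with every $V_i$. Put
\[
\|T^Nf\|^p_{\BL_A(U)}:=\sum_B\frac{|B\cap U|}{|B|}\mathrm{Br}_A(B),
\]
where the sum is over a boundedly overlapping cover. This quantity is subadditive in $U$. The triangle inequality holds up to a constant, provided the parameters $A$ are added.

\begin{theorem}\label{thm:broad}
Let $k\ge k_0(n)$ and assume \eqref{eq:contact}. For every $\epsilon>0$ there are $A$ and $C_\epsilon$ such that
\[
\|T^Nf\|_{\BL_A(\R^n)}^p\lesssim K^{C_\epsilon}N^\epsilon\cQ\,\|f\|_2^2\|f\|_\infty^{p-2}.
\]
\end{theorem}

Theorem \ref{thm:main} follows from this by the Bourgain--Guth induction, in the form of \cite[Section 11]{GHI19}. We check that it applies.
\begin{itemize}
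\item Splitting $f$ into $O(1/\epsilon)$ level sets and a negligible remainder replaces the norms on the right by $\|f\|_p^p$, at the cost of a factor $N^{O(\epsilon)}$.
\item In the narrow case, decoupling costs $K^{(m-1)/\mu+\epsilon}$ in the $p$-th power of the norm. Parabolic rescaling gives the factor $K^{2n-(n-1)p}=K^{2-4m/\mu}$. The total exponent $2-(3m+1)/\mu+\epsilon$ is negative.
\item Rescaling replaces $N$ by $N/K^2$, which does not increase $\cQ$.
\item After any number of rescalings, the matrices $H$ along the curves are the original ones, up to an additive constant and a congruence from a fixed compact set. So \eqref{eq:contact} holds uniformly.
\end{itemize}
It remains to prove Theorem \ref{thm:broad}.

\subsection{Preliminaries on wave packets}

Fix $\epsilon$ and put $s:=N^{-\epsilon}$. We write $X\lessapprox Y$ for $X\lesssim N^{O(\epsilon)}Y$, where the constant in $O(\epsilon)$ depends only on $n$ and $k$. We may assume that $N$ is large and that $K$ is at most a tiny power of $N$, since otherwise the theorem is trivial. Rapidly decaying errors are omitted.

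Let $\mathcal K(R,A)$ be the least constant such that
\[
\|T^Nf\|^p_{\BL_A(B_R)}\le\mathcal K(R,A)\|f\|_2^2
\]
for all balls $B_R$, and all $f$ with $\int_\theta|f|^2\le|\theta|$ for every cube $\theta$ of side $R^{-1/2}$. If $R\le s^{-C_*}$, then trivially $\mathcal K(R,A)\lessapprox1$. Here $C_*=C_*(n,k)$ is a large constant. So let $s^{-C_*}\le R\le N$, and denote
\begin{equation}\label{eq:par}
\tau:=\frac RN,\qquad\lambda:=R^{-\frac1{2k-2}},\qquad\delta:=\frac{R^{-1/2}}s=\frac{\lambda^{k-1}}s,\qquad\Lambda:=\max\Big\{1,\frac\tau\lambda\Big\}.
\end{equation}
Note that $\tau=\lambda$ when $R=R_*$. We choose $C_*$ so that $\lambda$ is smaller than any of the fixed powers of $s$ that occur below.

Translate and dilate $B_R$ to the unit ball. All lengths refer to these coordinates, unless we say otherwise. The curves become graphs $x=\gamma(t)$ with
\begin{equation}\label{eq:slow}
\partial_t^l\gamma=O(\tau^{l-1}),\qquad l\ge1 .
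\end{equation}
The frequency of a curve equals $Y(\tau\gamma(t),\tau t,\dot\gamma(t))$, where $Y$ is smooth and is a diffeomorphism in the last variable. In particular, if curves pass through two balls of radius $\rho$ whose times differ by $\rho'\gg\rho$, then their frequencies lie in a ball of radius $O(\rho/\rho')$.

We use the wave packet decomposition $f=\sum_{T\in\T}f_T$ on $B_R$ from \cite[Section 5]{GHI19}. Each $f_T$ is supported in a cube of side $\simeq R^{-1/2}$ with centre $y_T$. The function $T^Nf_T$ is negligible outside the $\delta$-neighbourhood of a curve $\gamma_T$ of frequency $y_T$.

For $\bS\subset\T$, define the \underline{mass} $\nu(\bS):=\sum_{T\in\bS}\|f_T\|_2^2$. Then $\|\sum_{\bS}f_T\|_2^2\lesssim\nu(\bS)\lesssim\|f\|_2^2$, and
\begin{equation}\label{eq:mass}
\nu\{T:|y_T-y|\le\rho\}\lesssim\rho^{2m}\qquad\text{for }\rho\ge R^{-1/2}.
\end{equation}
We write $\|\bS\|_U$ for the broad norm of $T^N\sum_{\bS}f_T$ on $U$, with $A$ a large enough constant depending on $\epsilon$.

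Cut the unit ball into \underline{windows} $J$, that is, slabs on which $t$ ranges over an interval of length $s$. Being \emph{near} $J$ means being within distance $O(s)$ of it. A system of families $\{\bS_J\}$ is \underline{local} if each packet belongs to $O(1)$ of them.

\begin{proposition}\label{prop:key}
There is a local system $\{\T_J\}$ such that $\|\T\setminus\T_J\|_J^p\lessapprox\cQ\,\nu(\T)$ for every window $J$.
\end{proposition}

This implies Theorem \ref{thm:broad}. Cover each window by balls of radius $s$. A tube meets $O(1)$ of these balls in each window. Applying the definition of $\mathcal K(sR,A)$ to the packets of $\T_J$ that meet a given ball, and summing, gives
\[
\mathcal K(R,A+A_1)\lesssim\mathcal K(sR,A)+N^{O(\epsilon)}\cQ
\]
for some $A_1=A_1(\epsilon)$. We iterate this at most $1/\epsilon$ times.

\subsection{The polynomial partitioning algorithm}

We use the algorithm of Hickman and Rogers \cite{HR19}. It was carried out for positive definite phases in \cite[Section 5]{GWZ24}, using the transverse equidistribution estimates of \cite{GHI19}. It does not need Bourgain's condition; see also \cite[Section 4.2]{DGGZ24}. We take all the Lebesgue exponents in the algorithm equal to $p$. The output is then as follows, in the coordinates before dilation.

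\begin{proposition}[\cite{HR19}, \cite{GWZ24}]\label{prop:alg}
Let $g\in L^2$, and let $B$ be a ball of radius $r_n\le N$. There are an integer $m\le i_0<n$, radii $r_n\ge\dots\ge r_{i_0}\ge1$ with $r_{i_0}\le N^\epsilon$, and numbers $D_i\ge1$ with $r_iD_i\lessapprox r_{i+1}$. There are also families $\{g_S\}_{S\in\fS_i}$, of which the one with $i=n$ consists of $g$ alone. They satisfy
\begin{align*}
\|T^Ng\|^p_{\BL_A(B)}&\lessapprox\sum_{S\in\fS_{i_0}}\|g_S\|_2^p,\\
\sum_{S\in\fS_i}\|g_S\|_2^2&\lessapprox D_i\sum_{S\in\fS_{i+1}}\|g_S\|_2^2,\\
\max_{S\in\fS_i}\|g_S\|_2^2&\lessapprox\Big(\frac{r_i}{r_{i+1}}\Big)^{\frac{n-1-i}2}D_i^{-i}\max_{S\in\fS_{i+1}}\|g_S\|_2^2
\end{align*}
for $i_0\le i<n$.

For $i_0<i<n$, each $S\in\fS_i$ consists of a ball of radius $r_i$ meeting $B$ and an $i$-dimensional transverse complete intersection $Z$ of degree $O_\epsilon(1)$. The function $g_S$ is a sum of packets of scale $r_i$ that are tangent to $Z$ in this ball. For $i=i_0$, $g_S$ is a sum of packets through a ball of radius $r_{i_0}$.

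Each $g_S$ is obtained from $g$ by repeatedly selecting wave packets, at geometrically decreasing scales. Once the selections are fixed, $g\mapsto g_S$ is a linear map with $L^2$ norm $\lessapprox1$.
\end{proposition}

We spell out tangency in the dilated coordinates. A \underline{grain} of length $\ell\in[\delta,s]$ consists of
\begin{itemize}
\item a ball $B$ of radius $\ell$ and a time interval $I$ of length $\simeq\ell$,
\item a transverse complete intersection $Z$ of dimension $m+1$ and degree $O_\epsilon(1)$,
\item a thickness $h$ with $s\ell^{1/2}\delta\le h\le\ell^{1/2}\delta$.
\end{itemize}
A packet $T$ is \underline{attached} to the grain if there is a curve $\tilde\gamma_T$, with frequency $y_T+O(h/\ell)$, such that for all $t\in I$:
\begin{enumerate}
\item $|\tilde\gamma_T(t)-\gamma_T(t)|\lesssim\delta$, and $(\tilde\gamma_T(t),t)\in\mathcal N_h(Z\cap2B)$;
\item the tangent of $\tilde\gamma_T$ at time $t$ makes an angle $O(h/\ell)$ with $T_zZ$, for all $z\in Z\cap2B$ within $2h$ of $(\tilde\gamma_T(t),t)$.
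\end{enumerate}
By Wongkew's theorem \cite{Won93}, the part of $Z$ in a ball of radius $\rho$ is covered by $O((\rho/\rho')^{m+1})$ balls of radius $\rho'\le\rho$.

Let $\omega_J(\bS)$ be the largest mass of a subfamily of $\bS$ that is attached to one grain near $J$, or whose curves pass through one ball of radius $C\delta$ near $J$.

\begin{lemma}\label{lem:inv}
Let $\vartheta:=1/(8m)$. For every $\bS\subset\T$ and every window $J$,
\[
\|\bS\|_J^p\lessapprox\cQ\,\nu(\bS)\big(\Lambda\lambda^{-m}\nu(\bS)^{1-\vartheta}\omega_J(\bS)^\vartheta\big)^{1/\mu}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:alg} to $g=\sum_{\bS}f_T$ on each of the $\lessapprox1$ balls of radius $s$ that cover $J$. Let $i_1=\max\{i_0,m+1\}$ and $D=\prod_{i\ge i_1}D_i$. Since $r_iD_i\lessapprox r_{i+1}$ and $n-1+i\ge3m+1$ for $i\ge i_1$,
\begin{equation}\label{eq:first}
\max_{S\in\fS_{i_1}}\|g_S\|_2^2\lessapprox D^{-(3m+1)/2}\nu(\bS).
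\end{equation}

When a packet is expanded at a smaller scale $r$, the non-negligible new packets lie in a constant dilate of the old tube, and their frequencies move by $O(r^{-1/2})$ \cite[Section 9]{GHI19}. These displacements sum geometrically along the algorithm. Hence, for $S\in\fS_{i_1}$, the only $f_T$ that contribute to $g_S$ are attached to one of $O(1)$ grains, or pass through one ball of radius $C\delta$. Therefore
\begin{equation}\label{eq:second}
\max_{S\in\fS_{i_1}}\|g_S\|_2^2\lessapprox\omega_J(\bS).
\end{equation}

If $i_0=m$, the last stage of the algorithm contributes the additional factor
\[
D_m\big(r_{m+1}^{-m/2}D_m^{-m}\big)^{1/\mu}\lessapprox R^{1-\frac{3m}{2\mu}},
\]
because $D_m\lessapprox r_{m+1}\le R$ and $\mu>3m/2$. In either case,
\[
\|T^Ng\|^p_{\BL_A(B)}\lessapprox D\,\nu(\bS)\Big(R^{\mu-\frac{3m}2}\max_{S\in\fS_{i_1}}\|g_S\|_2^2\Big)^{1/\mu}.
\]
Take the geometric mean of \eqref{eq:first} and \eqref{eq:second} with weights $1-\vartheta$ and $\vartheta$. The resulting power of $D$ is non-positive, since $(1-\vartheta)(3m+1)\ge2\mu$. Finally, $R^{\mu_k-3m/2}=\lambda^{-m}$ and $R/R_*\le\Lambda$, so $R^{\mu-3m/2}\le\cQ^\mu\Lambda\lambda^{-m}$.
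\end{proof}

\subsection{Polynomial Wolff axioms at several times}

\begin{lemma}\label{lem:pwa}
Consider $L\le k$ grains of length at least $\ell$, whose time intervals are pairwise $s$-separated. The packets attached to all of them have total mass
\[
\lessapprox\tau^m(\lambda/\tau)^{k-1}\ell^{-k/L}.
\]
\end{lemma}

\begin{proof}
In this proof we return to the variables of $\phi$. There $B_R$ has radius $\tau$, and the tubes have width $\varrho:=\delta\tau$.

For each grain, Wongkew's theorem shows that at most times in $I$ the slice of $\mathcal N_{C\varrho}(Z\cap2B)$ has measure $\lesssim\varrho^m\tau^m$. Choose $k+1$ such times $t_0,\dots,t_k$, with at most $\lceil(k+1)/L\rceil$ from each grain. We can arrange that times from the same grain are $c\ell\tau$-separated. Let $\Sigma_l\subset\R^{2m}$ be the slice at $t_l$. By \eqref{eq:contact}, for every matrix $M$,
\begin{equation}\label{eq:lower}
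\max_l\|\wedge^{m+1}(M-H(t_l;y,w))\|\gtrsim(s\tau)^k\ell^{k/L}.
\end{equation}

Let $\Sigma_l'$ be the slice defined with $C/2$ in place of $C$. Suppose that $T$ is attached to all the grains and $|y-y_T|\lesssim R^{-1/2}$. Then the curve of frequency $y$ through a point of $\gamma_T$ stays within $O(\varrho)$ of $\gamma_T$ in the ball. By \eqref{eq:mass}, it is enough to bound the measure of the set of $y$ for which some $w$ satisfies $X(t_l;y,w)\in\Sigma_l'$ for all $l$.

At the cost of a factor $\lessapprox1$, restrict $(y,w)$ to a cube of side $s$, with centre $(y_0,w_0)$. There we replace each $X(t_l;\cdot)$ by a Taylor polynomial $X_l$ of degree $O(1/\epsilon)$, with $C^1$ error at most $s\varrho$. Let $\Omega$ be the set of $y$ for which some $w$ in the cube has $\operatorname{dist}(X_l(y,w),\Sigma'_l)\le\varrho$ for all $l$. This is a semi-algebraic set of complexity $O_\epsilon(1)$. We can choose such a $w=w(y)$ semi-algebraically with bounded complexity, and it is $C^1$ outside a null set \cite{BCR98}.

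Let $U$ range over a finite $\frac14$-net in the orthogonal group. The map
\[
y\mapsto X_l\big(y,\,w(y)+\varrho U(y-y_0)\big)
\]
sends $\Omega$ into $\Sigma_l$, and each of its fibres contains $O_\epsilon(1)$ regular points. By \eqref{eq:var}, its Jacobian determinant is comparable to
\[
\big|\det\big(M_l(y)+\varrho U+O(s\varrho)\big)\big|,\qquad M_l(y):=Dw(y)-H(t_l;y,w(y)).
\]
Write $M_l(y)=O_1\operatorname{diag}(\sigma_i)O_2$ with $O_1,O_2$ orthogonal and $\sigma_i\ge0$. If $\|U-O_1O_2\|\le\frac14$, this determinant is
\[
\gtrsim\prod_i(\sigma_i+\varrho)\ge\varrho^{m-1}\|\wedge^{m+1}M_l(y)\| .
\]
Now apply the area formula, sum over $U$ and $l$, and use \eqref{eq:lower}. This gives
\[
|\Omega|\,\varrho^{m-1}(s\tau)^k\ell^{k/L}\lesssim\varrho^m\tau^m .
\]
The lemma follows, since $\varrho\tau^{-k}\lessapprox(\lambda/\tau)^{k-1}$.
\end{proof}

For $0<\Theta\le1$, we call $\bS$ \underline{$\Theta$-thin} if
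\[
\nu\{T\in\bS:|y_T-y|\le\rho\}\lesssim\Theta\rho^m\qquad\text{for all $y$ and all }\rho\ge\delta .
\]
Such a family has mass $\lesssim\Theta$. By \eqref{eq:mass}, every family is $1$-thin.

\begin{lemma}\label{lem:remove}
Let $\bS$ be $\Theta$-thin.
\begin{enumerate}
\item[(a)] Let $\delta^{1/3}\le\xi\le1$. There is a local system $\{\bS_J\}$ such that the packets of $\bS\setminus\bS_J$ through any ball of radius $C\xi^3$ near $J$ have mass $\lessapprox\Theta\xi$.
\item[(b)] Suppose that $k$ is large in terms of $n$, and that $\tau^m\le\Theta\le\lambda^m\Lambda^{2m}$. There is a local system $\{\bS_J\}$ such that $\|\bS'\|_J^p\lessapprox\cQ\,\nu(\bS')$ for all $\bS'\subset\bS\setminus\bS_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $J$. As long as possible, select from the remaining packets a family of mass at least $\Theta\xi$ passing through one such ball. This produces $O(\xi^{-1})$ families.

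Call a packet exceptional if it is selected for two windows at distance more than $C's$, with $C'$ large. Two families from such windows share mass $\lesssim\Theta(\xi^3/s)^m$, by thinness. The exceptional packets therefore have mass $\lessapprox\Theta\xi^{3m-2}\le\Theta\xi$. Let $\bS_J$ consist of the non-exceptional packets selected for $J$.

(b) If $\Lambda=1$, Lemma \ref{lem:inv} allows $\bS_J=\emptyset$. Otherwise $\Lambda=\tau/\lambda$, and we put
\[
\xi:=\Lambda^{-24m^2},\qquad L:=144m^2 .
\]
Since $\Lambda\le\lambda^{-1}$, we have $\xi^3\ge\delta$ when $k$ is large.

Repeat the selection in (a), now with families attached to a grain near $J$ of length at least $\xi^3$. Call a packet exceptional if it is selected for $L$ windows at mutual distance more than $C's$. By Lemma \ref{lem:pwa}, the exceptional packets have mass
\[
\lessapprox\xi^{-L}\,\Theta\,\Lambda^{1-k}\xi^{-3k/L}=\Theta\,\xi^{-L}\Lambda^{1-k/2}\le\Theta\xi,
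\]
provided $k\ge2+48m^2(L+1)$. The non-exceptional selected packets again form a local system. Let $\{\bS_J\}$ be its union with the system from (a).

The packets attached to a grain of length less than $\xi^3$ pass through a ball of radius $C\xi^3$. Hence $\omega_J(\bS\setminus\bS_J)\lessapprox\Theta\xi$. To finish, apply Lemma \ref{lem:inv} and note that
\[
\Lambda\lambda^{-m}\Theta\,\xi^\vartheta\le\Lambda^{2m+1-3m}\le1 .\qedhere
\]
\end{proof}

If $\tau\ge\lambda^{1/2}$, then $\lambda^m\Lambda^{2m}\ge1$. In this case Proposition \ref{prop:key} follows from Lemma \ref{lem:remove}(b) with $\bS=\T$ and $\Theta=1$. From now on we assume $\tau\le\lambda^{1/2}$. We will split $\T$ into thin families that hardly interact.

\subsection{From grains to sheets}

Denote
\[
\tilde\tau:=\max\{\tau,\lambda\}\in[\lambda,\lambda^{1/2}],\qquad\beta:=\lambda^{16m^2},\qquad\eta:=\tilde\tau^{\,q-1},
\]
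where $q=q(n)$ is an integer to be chosen. A \underline{sheet} based at time $t_0$ is a map
\begin{equation}\label{eq:sheet}
\Phi(x,t)=\Pi\big(x-x_0-(t-t_0)v_0\big)+e(x,t)\in\R^m .
\end{equation}
Here $\Pi$ is an orthogonal projection of rank $m$, $|v_0|\lesssim1$, and $|\nabla e|+|\nabla^2e|\lesssim\tau$ for $|t|\le2$. The \underline{plane} of the sheet is the kernel of $(x,t)\mapsto\Pi(x-tv_0)$, which has dimension $m+1$. A packet $T$ \underline{lies on} the sheet if
\begin{equation}\label{eq:on}
|\Phi(\gamma_T(t),t)|+\Big|\frac d{dt}\Phi(\gamma_T(t),t)\Big|\le\eta\qquad\text{for }|t|\le2,\ |t-t_0|\ge s .
\end{equation}

\begin{lemma}\label{lem:sheet}
There is $C_1=C_1(n)$, independent of $q$, such that the following holds when $k$ is large in terms of $n$ and $q$. Every family of mass at least $\beta$ that is attached to a grain of length at least $\beta^3$ has a subfamily of mass at least $\lambda^{C_1}$ that lies on a sheet.
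\end{lemma}

\begin{proof}
Let $\varsigma\in[\delta\beta^{-4},\beta^4]$ be a parameter. In this proof, the exponent in $\beta^{O(1)}$ depends only on $n$; in particular it does not depend on $\varsigma$, $q$ or $k$. The quantities $\ell$, $h/\delta$, $s$ and all implicit constants are of this form. Let $I_0$ and $I_1$ be the first and last thirds of $I$.

\medskip
\emph{Step 1. Localisation to a narrow tube.}
Cover $Z\cap2B$ by $O(\varsigma^{-m-1})$ balls of radius $\varsigma$. Each curve $\tilde\gamma_T$ meets the doubles of at least $\beta^{O(1)}\varsigma^{-2}$ pairs of these balls, the first at a time in $I_0$ and the second at a time in $I_1$. Hence some pair is met by a subfamily $\bS$ with
\[
\nu(\bS)\ge\beta^{O(1)}\varsigma^{2m}.
\]
The curves $\gamma_T$ and $\tilde\gamma_T$ with $T\in\bS$ are all within $\beta^{-O(1)}\varsigma$ of each other in $C^1$.

\medskip
\emph{Step 2. A large bush.}
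Let $\mathcal Z$ be a maximal $h$-separated set among the points of $Z\cap2B$ that lie within $h$ of these curves. The curves stay in a tube of width $\beta^{-O(1)}\varsigma$, so Wongkew's theorem gives
\[
\#\mathcal Z\le\beta^{-O(1)}\varsigma^m\delta^{-m-1}.
\]
For $T\in\bS$ and $t\in I$, choose $\pi(T,t)\in\mathcal Z$ within $2h$ of $(\tilde\gamma_T(t),t)$.

Pick $T\in\bS$ with probability proportional to its mass, and pick $t\in I_0$ and $t'\in I_1$ uniformly. Put $\pi=\pi(T,t)$ and $\pi'=\pi(T,t')$. By \eqref{eq:mass}, every value of the pair $(\pi,\pi')$ has probability at most
\[
P_*:=\beta^{-O(1)}(\delta/\varsigma)^{2m}\delta^2 .
\]
For $z\in\mathcal Z$, let $\Gamma(z)$ be the set of $z'$ for which $(z,z')$ has positive probability. Each $z'$ belongs to at least $\mathbb P(\pi'=z')/P_*$ of the sets $\Gamma(z)$. By the Cauchy--Schwarz inequality,
\[
\sum_z\mathbb P\big(\pi'\in\Gamma(z)\big)\ge\frac1{P_*}\sum_{z'}\mathbb P(\pi'=z')^2\ge\frac1{P_*\,\#\mathcal Z}.
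\]
So some $z_0=(x_0,t_0)\in\mathcal Z$ satisfies
\[
\mathbb P(\pi'\in\Gamma(z_0))\ge\frac1{P_*(\#\mathcal Z)^2}\ge\beta^{O(1)}.
\]

The velocities $v$ with $(v,1)\in T_{z_0}Z$ form an affine $m$-plane $\{v:\Pi(v-v_0)=0\}$. Take $v_0$ within $O(h/\ell)$ of the velocity of one of the curves $\tilde\gamma_T$ that pass within $2h$ of $z_0$. Let $\gamma_0$ be the curve through $z_0$ with velocity $v_0$.

Let $v(x,t)$ be the velocity at $z_0$ of the curve that joins $z_0$ to $(x,t)$. If $\pi(T,t')\in\Gamma(z_0)$, then $(\gamma_T(t'),t')$ is $O(\delta)$-close to a curve that passes $O(\delta)$-close to $z_0$, and whose velocity there is $O(\delta/\ell)$-close to the above $m$-plane. Thus
\[
G_T(t):=\Pi\big(v(\gamma_T(t),t)-v_0\big)
\]
is $O(\delta/\ell)$ at $t=t'$.

To summarise, there are $b=\beta^{O(1)}$ and a subfamily of mass at least $b\varsigma^{2m}$, each member of which has the following two properties:
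\begin{itemize}
\item $\|\gamma_T-\gamma_0\|_{C^1}\le\varsigma/b$;
\item $|G_T|\le\delta/b$ on a set of times of measure at least $b$, at distance at least $b$ from $t_0$.
\end{itemize}
We may assume $b\le\beta^2$, and we now fix $\varsigma:=b^3\tilde\tau$. Then $b\varsigma^{2m}\ge\lambda^{C_1}$ with $C_1$ depending only on $n$.

\medskip
\emph{Step 3. Extension to all times.}
In the variables of $\phi$, the initial velocity of a short arc is a smooth function of its difference quotient and its duration. Hence
\begin{equation}\label{eq:vel}
v(x,t)=u+\sigma\mathcal E(u,\sigma),\qquad u=\frac{x-x_0}{t-t_0},\quad\sigma=\tau(t-t_0),
\end{equation}
where $\mathcal E$ has uniformly bounded derivatives. Put $D:=\gamma_T-\gamma_0$. Then
\[
G_T(t)=\Psi\Big(\frac{D(t)}{t-t_0},\ \tau(t-t_0)\Big),
\]
where $\Psi$ has uniformly bounded derivatives. Replace $\Psi$ by its Taylor polynomial of degree $q$ in the first variable, and multiply by $(t-t_0)^q$. We obtain
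\[
G^*(t)=\sum_{|\alpha|\le q}(t-t_0)^{q-|\alpha|}\,D(t)^\alpha\,c_\alpha(\tau(t-t_0)),
\]
which is smooth on $[-2,2]$. Each term is a product of $q$ factors that obey \eqref{eq:slow} and one smooth function of $\tau t$. Therefore
\[
\|\partial_t^{2q}G^*\|_\infty\lesssim\tau^q .
\]

For $|t-t_0|\ge b$, the Taylor remainder satisfies
\[
|G^*-(t-t_0)^qG_T|\lesssim(b^2\tilde\tau)^{q+1}/b .
\]
If $k$ is large in terms of $n$ and $q$, then $\delta\le b^{2q+1}\tilde\tau^q$. By Step 2, it follows that $|G^*|\lesssim b^{2q}\tilde\tau^q$ at $2q$ points that are $cb$-separated.

The Lagrange interpolation polynomial at these points has $C^1$ norm $\lesssim\tilde\tau^q$. Its difference from $G^*$ has $2q$ zeros, and so has $C^1$ norm $\lesssim\tau^q$ by Rolle's theorem. Thus $\|G^*\|_{C^1}\lesssim\tilde\tau^q$. Returning to $G_T$, we get
\[
|G_T|+|G_T'|\lesssim s^{-q-2}\tilde\tau^q\ll\eta\qquad\text{for }|t-t_0|\ge s .
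\]

Finally, let $\chi$ be a cutoff equal to $1$ near the relevant velocities, and put
\[
e(x,t):=\tau(t-t_0)^2\chi(u)\,\Pi\mathcal E(u,\sigma).
\]
Its first and second derivatives are $O(\tau)$, so \eqref{eq:sheet} defines a sheet. By \eqref{eq:vel}, we have $\Phi(\gamma_T(t),t)=(t-t_0)G_T(t)$ for $|t-t_0|\ge s$. This gives \eqref{eq:on}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Take $q$ to be an integer with $q\ge20C_1+13$. Then fix $k_0(n)$ so large that Lemmas \ref{lem:remove} and \ref{lem:sheet} apply, and so that $\delta\le\min\{\eta,\beta^3\}$.

As long as possible, remove from $\T$ a family of mass at least $\lambda^{C_1}$ that lies on a sheet, and assign its packets to that sheet. This uses $O(\lambda^{-C_1})$ sheets. Let $\T^1$ be the set of removed packets, and let $\T^0:=\T\setminus\T^1$.

\medskip
\emph{The packets in $\T^0$.}
By Lemma \ref{lem:sheet}, the packets of $\T^0$ attached to any grain of length at least $\beta^3$ have mass less than $\beta$. Apply Lemma \ref{lem:remove}(a) with $\Theta=1$ and $\xi=\beta$. This gives a local system $\{\T_J^0\}$ with $\omega_J(\T^0\setminus\T^0_J)\lessapprox\beta$. Since $\Lambda\lambda^{-m}\le\lambda^{-2m}=\beta^{-\vartheta}$, Lemma \ref{lem:inv} yields
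\begin{equation}\label{eq:T0}
\|\T^0\setminus\T^0_J\|_J^p\lessapprox\cQ\,\nu(\T).
\end{equation}

\medskip
\emph{The packets in $\T^1$.}
We may assume $\T^1\ne\emptyset$, so that $\nu(\T)\ge\lambda^{C_1}$. Choose a maximal $\tilde\tau$-separated set of $(m+1)$-planes $W$. Assign each sheet to a plane $W$ within $\tilde\tau$ of its own plane. This splits $\T^1$ into families $\T_W$.

By \eqref{eq:on} and \eqref{eq:slow}, the velocities of the curves in $\T_W$ are within $O(\tilde\tau)$ of one affine $m$-plane. Their frequencies are therefore within $O(\tilde\tau)$ of one smooth $m$-dimensional submanifold. By \eqref{eq:mass}, $\T_W$ is $\tilde\tau^m$-thin. Since $\tilde\tau=\lambda\Lambda$, Lemma \ref{lem:remove}(b) applies with $\Theta=\tilde\tau^m$, and gives local systems $\{\T_{W,J}\}_J$.

Let $\T^1_J$ consist of $\bigcup_W\T_{W,J}$, together with the packets whose sheet is based within $3s$ of $J$. This is a local system. Fix $J$, and put $\bS_W:=\T_W\setminus\T_J^1$. The packets of $\bS_W$ satisfy \eqref{eq:on} on the $s$-neighbourhood of $J$, and
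\begin{equation}\label{eq:groups}
\sum_W\|\bS_W\|_J^p\lessapprox\cQ\,\nu(\T).
\end{equation}

Split the planes $W$ into $O(1)$ classes that are $C_0\tilde\tau$-separated, with $C_0$ large. By the triangle inequality it is enough to treat one class. Let $\bS$ be the union of the $\bS_W$ in this class.

Cover $J$ by boundedly overlapping balls of radius $\eta$. Call such a ball \emph{mixed} if its double meets tubes from two different families $\bS_W$. On a ball that is not mixed, only one $\bS_W$ contributes. The total contribution of these balls is therefore bounded by \eqref{eq:groups}. For the mixed balls we need two observations.

First, there are $O(\lambda^{-2C_1-1}\eta^{-m})$ of them. On a mixed ball we have $|\Phi|+|\Phi'|\lesssim\eta$ for two sheets $\Phi,\Phi'$ whose planes are at distance $\gtrsim C_0\tilde\tau$. The zero set of $\Phi$ is a graph over its plane, with Lipschitz constant $O(\tau)$. On this graph, some component of $\Phi'$ has derivative at least $\tilde\tau$ in a fixed direction. So each pair of sheets accounts for $O(\tilde\tau^{-1}\eta^{-m})$ balls.

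Second, the packets of $\bS$ that meet a ball of radius $2\eta$ have mass $O(\lambda^{-C_1}\eta^m)$. Indeed, consider those on one sheet. By \eqref{eq:on} and the bound on $\nabla^2\Phi$, their velocities in the ball are within $O(\eta)$ of one affine $m$-plane. By \eqref{eq:mass}, their mass is $O(\eta^m)$.

On each mixed ball, apply Lemma \ref{lem:inv} to the packets that meet its double, with the trivial bound $\omega_J\le\nu$. Recall that $m<\mu\le2m$ and $\eta\le\lambda^{(q-1)/2}$. The mixed balls contribute in total
\begin{align*}
&\lessapprox\cQ\,\lambda^{-2m/\mu}\cdot\lambda^{-2C_1-1}\eta^{-m}\cdot\big(\lambda^{-C_1}\eta^m\big)^{1+1/\mu}\\
&\le\cQ\,\lambda^{-4C_1-3}\eta^{1/2}\le\cQ\,\lambda^{C_1}\le\cQ\,\nu(\T).
\end{align*}
Hence $\|\T^1\setminus\T_J^1\|_J^p\lessapprox\cQ\,\nu(\T)$. Together with \eqref{eq:T0}, this proves Proposition \ref{prop:key} with $\T_J:=\T_J^0\cup\T_J^1$. The proof of Theorem \ref{thm:main} is complete. \qed

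\end{document}
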